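# The Landau bound, and triviality of nonpolynomial and two-component scalar fields in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on nearest-neighbour scalar fields on $\mathbb Z^4$, at arbitrary bare coupling. First, the renormalised coupling of the Ising and $\phi^4$ models is at most $C/\log\xi$, where $\xi$ is the correlation length. This is the rate predicted by Landau. Second, all scaling limits in the symmetric phase are Gaussian for the XY model, for the two-component $|\phi|^4$ model, and for every superquadratic one-component potential that is convex in $\phi^2$. The potential need not be polynomial and may depend arbitrarily on the cutoff.

## 1. Results

Let $N\in\{1,2\}$ and let $\nu$ be a rotation-invariant probability measure on $\mathbb R^N$. On a finite set $\Lambda\subset\mathbb Z^4$ consider the measure proportional to
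$$\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\phi_x\cdot\phi_y\Big)\prod_{x\in\Lambda}\nu(d\phi_x),$$
and let $\langle\cdot\rangle$ be its limit as $\Lambda\uparrow\mathbb Z^4$. Put
$$G(x-y)=\langle\phi^1_x\phi^1_y\rangle,\qquad \chi=\sum_xG(x),\qquad\beta_c=\sup\{\beta:\chi<\infty\}.$$
We write $|x|$ for the sup norm, $B_r=\{|x|\le r\}$, $\phi^a(f)=\sum_x f(x)\phi^a_x$ and $f_L(x)=e^{-|x|/L}$. Let $U_4$ be the fourth cumulant of $\phi^1$, and $U_4(f)$ that of $\phi^1(f)$. For $\beta<\beta_c$ the correlation length and the renormalised coupling are
$$\xi^2=\frac1{8\chi}\sum_x\|x\|_2^2\,G(x),\qquad g_R=-\frac1{\chi^2\xi^4}\sum_{x,y,z}U_4(0,x,y,z).$$

**Previous results.** Aizenman [A] and Fröhlich [F] proved triviality in dimensions $d>4$, the latter also for $N=2$. In $d=4$, the rigorous renormalisation group controls small bare coupling [GK, HT, BBS].

At arbitrary coupling, the best result is that of Aizenman and Duminil-Copin [ADC], extended to other interactions by Panis [P]. It covers one-component measures in the Griffiths–Simon class, and bounds the deviation from Wick's law by $(\log L)^{-c}$ for an unspecified $c>0$. It does not cover $N=2$ or general potentials.

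Nonpolynomial bare actions have been proposed as a way around triviality [HH]. Kopper [K] recently constructed asymptotically free solutions of the flow equations with such bare actions, leaving their stability and reflection positivity open.

**Theorem 1 (Landau bound).** Let $N=1$, and let $\nu$ be the Ising measure or be proportional to $e^{-\lambda\phi^4-b\phi^2}d\phi$, with any $\lambda>0$ and $b\in\mathbb R$. There is an absolute constant $C$ such that:

(a) $0\le -U_4(f_L)\le \dfrac{C}{\log L}\,\langle\phi(f_L)^2\rangle^2$ for all $\beta\le\beta_c$ and $L\ge2$;

(b) $0\le g_R\le \dfrac C{\log\xi}$ for all $\beta<\beta_c$ with $\xi\ge2$.

Since $\xi$ is the ratio of the cutoff to the renormalised mass, (b) says that this ratio cannot exceed $e^{C/g_R}$, whatever the bare parameters.

Call $\nu$ *admissible* if both of the following hold.

- Either $\nu$ is uniform on a sphere, or $\nu\propto e^{-U(|\phi|^2/2)}d\phi$ with $U:[0,\infty)\to\mathbb R$ continuous and convex and $U(\tau)/\tau\to\infty$.
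- If $N=2$, then $\nu$ has the Lee–Yang property:
$$\int e^{h\cdot\phi}d\nu=\mathcal F(h\cdot h/2),\qquad \mathcal F(a)=e^{\alpha_0a}\prod_{i\ge1}(1+\alpha_ia),\quad\alpha_i\ge0.\tag{1.1}$$

For $N=1$ this includes every even entire non-quadratic potential whose Taylor coefficients beyond the mass term are nonnegative. Many such measures lack the Lee–Yang property [N], and so lie outside the Griffiths–Simon class. For $N=2$ it includes the XY and $|\phi|^4$ models [DN].

**Theorem 2 (triviality).** There is a function $\varepsilon(L)$, tending to $0$ as $L\to\infty$, with the following property. For every admissible $\nu$, every $\beta\le\beta_c$, every $L\geq 1$ and all test functions with $|h_i|\le f_L$,
$$\Big|\Big\langle\prod_{i=1}^{2k}\phi^{a_i}(h_i)\Big\rangle-\sum_{\text{pairings}}\prod_{\{i,j\}}\langle\phi^{a_i}(h_i)\phi^{a_j}(h_j)\rangle\Big|\le\varepsilon(L)\,k^2(2k-1)!!\,\langle\phi^1(f_L)^2\rangle^k .$$

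The variance $\langle\phi^1(f_L)^2\rangle$ is comparable to that of the block spin in $B_L$. By the method of moments, every scaling limit in the sense of [ADC] is therefore Gaussian, even if $\nu$ and $\beta$ depend on $L$. In particular, no admissible bare action yields an interacting asymptotically free limit.

We do not treat $N\ge3$, the broken phase, potentials that are not convex in $|\phi|^2$, or the momentum-dependent bare actions of [K]. We do not prove a lower bound matching Theorem 1.

**Method.** For Theorem 1, the Ding–Song–Sun inequality [DSS] gives a monotonicity of the *inverse* covariance matrix. This bounds $U_4$ by the capacity of one path. We estimate that capacity through the concentration of a Green potential, an idea from Lawler's work on random walks [L].

For Theorem 2 we show that two independent Brydges–Fröhlich–Spencer paths meet infinitely often. The use of mixing across many scales follows [ADC]. We replace their switching argument by a weak coupling of two copies of the system.

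## 2. Tools

Rescale $\phi$ so that $\beta=1$, and put $s_0=\int(\phi^1)^2d\nu$. Let $\gamma=(-\Delta)^{-1}$, so that $\gamma(x)\asymp(1+|x|)^{-2}$. Kernels act as matrices, and $(\cdot,\cdot)$ is the $\ell^2$ product. Constants $c,C$ are absolute unless stated otherwise. Throughout, $\nu$ is admissible and $\beta\le\beta_c$.

### 2.1 Paths

We recall the representation of [BFS, F] on a finite graph with couplings $J\ge0$. Put $g^{(0)}=e^{-U}$ and $g^{(k+1)}(\tau)=\int_\tau^\infty g^{(k)}$. Each $g^{(k)}$ is log-concave, so $g^{(k+1)}/g^{(k)}$ is nonincreasing.

An *environment* $n$ is a finitely supported function from sites to nonnegative integers. Let $\mathcal Z[n]$ and $G_n$ be the partition function and two-point function with site weights $g^{(n(x))}(|\phi_x|^2/2)$.

We identify a path $\omega$ with the environment that counts its visits, and write $m\cdot\omega=\sum_xm(x)\omega(x)$. With $J^\omega$ the product of the couplings along $\omega$, set
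$$z_n(\omega)=J^\omega\,\mathcal Z[n+\omega]/\mathcal Z[n],\qquad z=z_0 .$$
These weights are invariant under reversal of $\omega$. Repeated integration by parts gives
$$G_n(x,y)=\sum_{\omega:x\to y}z_n(\omega).\tag{2.1}$$
Likewise, a $2k$-point function is the sum, over pairings of equal components and over paths joining the pairs, of $z(\omega_1)z_{\omega_1}(\omega_2)z_{\omega_1+\omega_2}(\omega_3)\cdots$.

For $N\le2$ and arbitrary rotation-invariant site measures, the variables $\phi_x\cdot\phi_y$ and the increasing functions of single $|\phi_x|$ are nonnegatively correlated [G]. Interpolating geometrically between site weights gives:

- **(M1)** $G_n$ decreases with $n$ and increases with $J$.
- **(M2)** $\mathcal Z[n+m]/\mathcal Z[n]$ decreases with $J$.
- **(M3)** $z_{n+m}(\omega)\ge z_n(\omega)$ if $m\cdot\omega=0$.

Put $\tilde G_n=1+JG_n$. Cutting a path just after a visit to $w$ and using (M1) gives
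$$\sum_{\omega:x\to y}z_n(\omega)\,\omega(w)\le G_n(x,w)\tilde G_n(w,y).\tag{2.2}$$
Each further prescribed visit adds a factor $\tilde G_n$ to the chain. By (M3),
$$0\le G_n(x,y)-G_{n+m}(x,y)\le\sum_{w:\,m(w)>0}G_n(x,w)\tilde G_n(w,y).\tag{2.3}$$
Define $S_n(x,y;u,v)=\sum_{\omega:x\to y}z_n(\omega)G_{n+\omega}(u,v)$, which is symmetric in the two pairs. Then (2.2) and (2.3) give the tree bound
$$0\le G_n(x,y)G_n(u,v)-S_n(x,y;u,v)\le\sum_wG_n(x,w)\tilde G_n(w,y)\,G_n(u,w)\tilde G_n(w,v).\tag{2.4}$$
In particular $U_4\le0$. A function in place of an endpoint will mean summation against that function.

Spins of fixed length are obtained from $U(\tau)=k(\tau-\tau_0)^2$ as $k\to\infty$. All our finite-volume identities and inequalities pass to this limit.

### 2.2 Folding

The next lemma is a variant of the Messager–Miracle-Solé argument [MM].

**Lemma 3.** Let $x\mapsto x'$ be an involution of a finite graph that preserves $J$. Suppose the vertices split as $V\cup V_0\cup V'$, where $V_0$ is fixed pointwise and every edge between $V$ and $V'$ has the form $xx'$. Suppose $n(x)\le n(x')$ for $x\in V$, with equality if $N=2$. Then for $x,y\in V$,
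$$|G_n(x',y)-G_n(x',y')|\le G_n(x,y)-G_n(x,y').$$

*Proof.* Put $p_x=(\phi_x+\phi_{x'})/\sqrt2$ and $q_x=(\phi_x-\phi_{x'})/\sqrt2$. If $N=2$, reverse the sign of the second component of $q$. Condition on the absolute values of all components of $p$, $q$ and $\phi|_{V_0}$. The edges $xx'$ then contribute constants, and the other edges couple the signs ferromagnetically.

The weight of the pair $x,x'$ is $g^{(n(x))}(a+b)\,g^{(n(x'))}(a-b)$, where $a$ is fixed by the conditioning.

- If $N=1$, then $b=pq/2$. The weight is larger for $b>0$, because $g^{(n(x'))}/g^{(n(x))}$ is nonincreasing.
- If $N=2$, then $b=(p^1q^1-p^2q^2)/2$. The weight decreases with $|b|$ by log-concavity, so it is larger when the product of the four signs is positive.

In both cases Griffiths' first inequality gives $\langle q^1_xq^1_y\rangle\ge0$ and $\langle p^1_xq^1_y\rangle\ge0$. Together these are the claim. ∎

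### 2.3 The two-point function

Put $\chi_\ell=\sum_{x\in B_\ell}G(x)$ and $Z_\ell=\chi_\ell/\ell^2$. The following estimates are essentially those of [ADC, §5]. We give the argument because our class of measures is different.

**Lemma 4.** There is an absolute constant $A$ such that:

(a) $G\le A\gamma$; $G(y)\le G(x)$ if $|y|\ge4|x|$; and $|G(x)-G(y)|\le C(1+|x|)^{-3}$ if $x\sim y$.

(b) $Z_L\le CZ_\ell$ for $1\le\ell\le L$.

(c) $\hat G(p)\ge c\chi_\ell/(1+\ell^2|p|^2)$ for $\ell\ge1$ and $\beta<\beta_c$.

*Proof.* By monotone convergence assume $\beta<\beta_c$. The periodic two-point functions then converge to $G$, by the Simon–Lieb inequality [BFS]. So the infrared bound $\hat G(p)\le C|p|^{-2}$ of [FSS] applies, and $\chi_\ell\le C\ell^2$.

Lemma 3, applied to lattice reflections, shows that $G(x+e_1)\le G(x+e_i)\le G(x)$ when all coordinates of $x$ are nonnegative and $x_1=|x|$. This gives the second claim in (a). Hence $G(x)\le C\chi_{|x|}|x|^{-4}$ for $x\ne0$, which gives the first.

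By reflection positivity, the transverse Fourier transform of $G(k,\cdot)$ has the form $\int_0^1t^{|k|}d\mu(t)$ with $\mu\ge0$. Since $t^k(1-t)\le Ct^{\lfloor k/2\rfloor}/(k+1)$, we get $G(x)-G(x+e_1)\le C(1+|x|)^{-3}$ for $x$ as above. This completes (a). The same representation shows that, as a function of $p_i\in[0,\pi]$, $\hat G$ decreases and $(1-\cos p_i)\hat G$ increases.

By (M1) and (M2), $G(0)\ge s_0$ and $G\le s_0(1+JG)$. If $s_0<1/32$, this gives $\chi\le\frac43G(0)$ and $\xi<1$, and (b) and (c) are immediate.

Suppose $s_0\ge1/32$. The infrared bound is integrable, so $\hat G\ge c$ at some point with all $|p_i|\ge c$. The two monotonicity properties then give $\hat G\ge c$ everywhere.

Reflection positivity in the plane $x_1=x_2$ gives a similar representation in the variable $x_1-x_2$, with $t\in[-1,1]$. Keeping even values of $x_1-x_2$, we find that $\hat G(p)+\hat G(p+(\pi,\pi,0,0))$ decreases in $p_1-p_2\in[0,\pi]$ at fixed $p_1+p_2$. Using this three times gives $\hat G(\|p\|_1e_1)\le\hat G(p)+C\le C\hat G(p)$ for $\|p\|_1\le1$.

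Thus $\hat G(p)\asymp\hat G(|p|e_1)$. Integrating against Fejér kernels gives $\chi_\ell\asymp\hat G(e_1/\ell)$. Now (b) and (c) follow from the monotonicity properties along the axis. ∎

We record three consequences. Treating $|v|\le2|u|$ and $|v|>2|u|$ separately, (a) gives
$$\sup_u\sum_v\gamma(v)\,\big|G(v-u)-\mathbf 1_{|v|>|u|}G(v)\big|\le C.\tag{2.5}$$
The indicator here may be changed arbitrarily on $\{|v|=|u|\}$.

Next, $G(x)\le CZ_L|x|^{-2}$ for $|x|\ge L$. Hence
$$e^{-1}\chi_Lf_L(w)\le Gf_L(w)\le C\chi_L(1+|w|/L)^{-2},\qquad(f_L,Gf_L)\asymp L^4\chi_L.\tag{2.6}$$

Finally, by (2.2), paths between fixed points that leave $B_R$ have total weight $O(1/R)$, uniformly in $\Lambda$. The weights $z_n(\omega)$ converge monotonically as $\Lambda\uparrow\mathbb Z^4$. So §2.1 holds on $\mathbb Z^4$, with translation-invariant weights.

## 3. Proof of Theorem 1

**Proposition 5.** Let $\nu$ be as in Theorem 1, with $\beta<\beta_c$ and $s_0\ge1/32$. Let $\ell\ge2$, and let $f>0$ be summable with $f(x)\le e^{|x-y|/\ell}f(y)$ for all $x,y$. Put $F=Gf$. Then
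$$|U_4(f)|\le\frac C{Z_\ell^2\log\ell}\sum_wF(w)^4 .$$

*Deduction of Theorem 1.* If $s_0<1/32$, then (2.4) and (2.6) give (a) with the rate $CL^{-4}$, and (b) is vacuous. Otherwise, take $f=f_L$ and $\ell=L$. By (2.6), $\sum F^4\le CL^4\chi_L^4$, and (a) follows. It extends to $\beta_c$ by monotone convergence of the moments.

For (b) take $\ell=4\xi$, so that $\chi_\ell\ge\chi/2$ by Chebyshev's inequality. Take $f=f_L$ and use $\sum F^4\le\chi^4\sum f^4$. Divide by $\sum f^4$ and let $L\to\infty$. This gives $\sum_{x,y,z}|U_4(0,x,y,z)|\le C\chi^2\xi^4/\log\xi$. ∎

*Proof of Proposition 5.* The function $F$ satisfies the same regularity condition as $f$. Also $f\le CF/\chi_\ell$ and $\tilde Gf\le CF$. For bounded $\ell$ the claim follows from (2.4), so assume that $\ell$ is large.

Let $K=(-\Delta+M_0^2\ell^{-2})^{-1}$, with $M_0$ a large absolute constant. Then $K(x)\le C\gamma(x)e^{-3|x|/\ell}$ everywhere, and $K\ge c\gamma$ on $B_\ell$. Lemma 4 gives
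$$\hat G\ge cZ_\ell\hat K,\qquad \mathcal B:=\sum_vK(v)G(v)\ge c\sum_{2^k\le\ell}Z_{2^k}\ge cZ_\ell\log\ell.\tag{3.1}$$

We approximate the model by finite Ising systems [SG]. Each $x\in\Lambda$ becomes a Curie–Weiss block of $m$ exchangeable spins, and $\phi_x=q\sum_{a\in x}\sigma_a$. For the Ising model, $m=1$. Write $f_a=qf(x)$ for $a\in x$.

We let $m\to\infty$ and then $\Lambda\uparrow\mathbb Z^4$. All sums of two-point functions below converge by dominated convergence, and we write their limiting values.

**Step 1. Removing a set costs at most its capacity.** The Ding–Song–Sun inequality states that, in a finite ferromagnetic Ising model with any real external field $h$,
$$\langle\sigma_a;\sigma_b\rangle_h\le\langle\sigma_a\sigma_b\rangle_0 .$$
So the Hessian of the left side at $h=0$ is negative semidefinite. Thus $U_4(x,y,k,k)\le0$ for every real function $k$, of any sign. Consequently
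$$\partial_{J_{xy}}(k,Gk)\le2\,Gk(x)\,Gk(y),\qquad\text{that is,}\qquad\partial_{J_{xy}}(h,G^{-1}h)\ge-2h(x)h(y)$$
for all real $h$.

For a finite set $T$ of sites, let $G^T$ be the covariance after deleting the lattice bonds that touch $T$. If $h$ vanishes on $T$, the last inequality gives $(h,(G^T)^{-1}h)\le(h,G^{-1}h)$. Hence
$$(f,G^Tf)\ge2(f,h)-(h,G^{-1}h).$$
Choose $h=G(f-k)$ with $k=(G_{TT})^{-1}F_T$, where subscripts denote restriction. This yields
$$(f,(G-G^T)f)\le(F_T,(G_{TT})^{-1}F_T)=:\operatorname{cap}(T).\tag{3.2}$$

In infinite volume, suppose that $e\ge0$ is finitely supported and $Ke\ge F$ on $T$. Then $h=\min(F,Ke)$ equals $F$ on $T$. By (3.1),
$$\operatorname{cap}(T)\le CZ_\ell^{-1}(h,K^{-1}h)\le CZ_\ell^{-1}(e,Ke).\tag{3.3}$$
For the last inequality, consider an edge. Either $h=Ke$ at both ends, or $F<Ke$ at one end. In the second case $|\nabla F|\le C\ell^{-1}Ke$ at that end. So $|\nabla h|\le|\nabla Ke|+C\ell^{-1}Ke$, and the mass term of $K^{-1}$ absorbs the second summand.

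**Step 2. Random currents.** We use the standard random-current representation [A, AF]. Let $\mathbf P^{ab}$ be the law of two independent currents, the first with sources $\{a\}\triangle\{b\}$ and the second with none. Let $\mathcal C$ be the cluster of $a$ in their sum. Write $\langle ab\rangle=\langle\sigma_a\sigma_b\rangle$. The switching lemma and [ADC, Proposition A.3] give
$$\langle ab\rangle\mathbf P^{ab}(i\in\mathcal C)=\langle ai\rangle\langle ib\rangle,\qquad\langle ab\rangle\mathbf P^{ab}(i,j\in\mathcal C)\le\langle ai\rangle\langle ij\rangle\langle jb\rangle+\langle aj\rangle\langle ji\rangle\langle ib\rangle.\tag{3.4}$$

The *backbone* of the first current starts at $a$. At each vertex it inspects the uninspected edges in a fixed order and crosses the first odd one. It stops at $b$.

Let $\pi$ be a possible backbone from $a$ to $i$, with set of inspected edges $\bar\pi$, and put $\varrho(\pi)=\langle ai\rangle\mathbf P^{ai}(\pi)$. The event that an exploration begins with $\pi$ prescribes only the parities on $\bar\pi$. For a current with source set $D$, this event has weight $\varrho(\pi)\langle\sigma_D\sigma_a\sigma_i\rangle_{\setminus\bar\pi}$, where the subscript means that $\bar\pi$ is deleted.

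Let $\mathbf M=\sum_{a,b}f_af_b\langle ab\rangle\mathbf P^{ab}$, and let $T$ be the set of blocks visited by the backbone. In a four-point function, explore from one source. The three events that the exploration reaches a given other source before touching the blocks of the remaining two are disjoint. Griffiths' inequality therefore gives
$$\langle\phi(f)^4\rangle\ge3\,\mathbf M\big[(f\mathbf 1_{T^c},G^Tf\mathbf 1_{T^c})\big].$$
Since $\mathbf M$ has total mass $(f,Gf)$,
$$|U_4(f)|\le3\,\mathbf M\Big[(f,(G-G^T)f)+s_0\sum_{w\in T}f(w)^2\Big].\tag{3.5}$$

**Step 3. The potential of the cluster is concentrated.** Define
$$\mu(v)=mq^2\,|\mathcal C\cap v|,\qquad X_w=\frac{K(F\mu)(w)}{F(w)},\qquad\mathbf P_w=\frac1{F(w)}\sum_a\sum_{i\in w}f_a\,q\,\langle ai\rangle\mathbf P^{ai}.$$
Here $\mathbf P_w$ is a probability measure. Put $r(v)=F(v)/F(w)$. By (3.4) and exchangeability,
$$\mathbf E_w\mu(v)=G(v-w)r(v),\qquad\mathbf E_w[\mu(u)\mu(v)]\le G(u-v)\big[G(u-w)r(v)+G(v-w)r(u)\big].$$
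Similarly $\mathbf M[\mu(u)\mu(v)]\le2F(u)G(u-v)F(v)$, so
$$\mathbf M\big[(F\mu,K(F\mu))\big]\le2\mathcal B\sum F^4.\tag{3.6}$$

Take $w=0$ to lighten the notation. For $k=1,2$ we have $|r(v)^k-1|\le2\ell^{-1}|v|e^{2|v|/\ell}$. Hence $Kr^k\le C\gamma$ and $\sum_vK(v)G(v)|r(v)^k-1|\le C$. Thus $\mathbf E_0X_0=\mathcal B+O(1)$. By (2.5),
$$\mathbf E_0X_0^2\le2\sum_uK(u)G(u)r(u)\Big[\sum_{|v|>|u|}K(v)G(v)+C\Big]\le\mathcal B^2+C(\mathcal B+1).$$
So $\mathbf E_w(X_w-\mathcal B)^2\le C(\mathcal B+1)$ for every $w$.

Call a backbone $\pi$ from $a$ to $i\in w$ *good* if $\mathbf E^{ai}[X_w\mid\pi]\ge\mathcal B/2$, and *bad* otherwise. By the Jensen and Chebyshev inequalities,
$$\mathbf P_w(\text{bad})\le C/\mathcal B.\tag{3.7}$$

Continuing the backbone can only increase the expected cluster:
$$\mathbf E^{ab}[\mu(v)\mid\text{the backbone begins with }\pi]\ge\mathbf E^{ai}[\mu(v)\mid\pi].\tag{3.8}$$
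Indeed, consider the event that the cluster of a vertex $j$ is a given set $D$ not containing $a$. If $b\in D$, its conditional probability on the left is zero. Otherwise it equals the conditional probability on the right multiplied by
$$\langle ib\rangle_{\setminus(\bar\pi\cup D)}\big/\langle ib\rangle_{\setminus\bar\pi}\le1.$$
Summing over $D$ proves (3.8).

**Step 4. Construction of the charge.** Start with $e=0$ and follow the backbone. Suppose it reaches a new vertex $i$, in a block $w$, and the part traversed so far is good. Then add to $e(w)$ the least nonnegative amount that makes $Ke(w)\ge F(w)$.

Adding an amount $t$ in this way increases $(e,Ke)$ by at most $2tF(w)$. So the final charge satisfies $(e,Ke)\le2(e,F)$.

Each amount added is determined by the part already traversed. By (3.8), the Cauchy–Schwarz inequality and (3.6),
$$\frac{\mathcal B}2\,\mathbf M[(e,F)]\le\mathbf M[(e,K(F\mu))]\le\big(2\mathbf M[(e,F)]\big)^{1/2}\Big(2\mathcal B\sum F^4\Big)^{1/2}.$$
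Therefore $\mathbf M[(e,Ke)]\le32\,\mathcal B^{-1}\sum F^4$.

Let $T'\subset T$ be the set of blocks that were never treated. Every $w\in T$ contains a vertex $i$ at which the backbone either ends or leaves the block. Given the backbone up to its first visit to $i$, the total weight of such continuations is at most
$$qf(w)+\sum_{w'\sim w}\sum_{j\in w'}q^2\langle\sigma_j\phi(f)\rangle=q\,\tilde Gf(w).$$
The second term comes from lowering the current on the exit edge $ij$ by one. Summing over $i$ and using (3.7) gives
$$\mathbf M(w\in T)\le CF(w)^2,\qquad\mathbf M(w\in T')\le CF(w)^2/\mathcal B.\tag{3.9}$$

Now treat the blocks of $T'$ by the same rule. Each adds at most $2F(w)^2/K(0)\le CF(w)^2$ to $(e,Ke)$. The resulting charge satisfies $Ke\ge F$ on $T$ and
$$\mathbf M[(e,Ke)]\le C\mathcal B^{-1}\sum F^4 .$$

Insert (3.2) and (3.3) in (3.5) on the event $T\subset B_R$. Only finitely many sets $T$ occur there, so the limits in $m$ and $\Lambda$ may be taken. By (3.9), the complementary event contributes $o(1)$ as $R\to\infty$. We obtain
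$$|U_4(f)|\le C\Big(\frac1{Z_\ell\mathcal B}+\frac1{\chi_\ell^2}\Big)\sum F^4 .$$
The proposition follows from (3.1). ∎

## 4. Three lemmas for general potentials

The first lemma says that each intersection of paths costs at most a constant factor.

**Lemma 6.** There is an absolute $\kappa\in(0,1)$ such that $z_{n+m}(\omega)\ge\kappa^{m\cdot\omega}z_n(\omega)$.

*Proof.* Work in finite volume and absorb $n$ into the site weights. Write $\mathcal Z[k]=\hat{\mathcal Z}[k]\prod_xI_x(k(x))$, where $I_x(k)$ is the total mass of the $k$-th site weight at $x$.

With $a=N/2$, we have $I_x(k)/I_x(0)=E[\tau^k]/(a(a+1)\cdots(a+k-1))$. Here $E$ is the single-site expectation and $\tau=|\phi|^2/2$. Since $E\tau^{k+l}\ge E\tau^kE\tau^l$,
$$\frac{I_x(k+l)I_x(0)}{I_x(k)I_x(l)}\ge(1+2k)^{-l}\ge3^{-kl}.$$

By (M2), $\hat{\mathcal Z}$ is decreasing. Since $0\le\langle\phi_x\cdot\phi_y\rangle\le C$, deleting the bonds at $x$ changes $\hat{\mathcal Z}$ by a bounded factor, and the result does not depend on $k(x)$. Let $m'$ be $m$ restricted to the sites not visited by $\omega$. Then (M3) gives
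$$\hat{\mathcal Z}[m+\omega]\ge c^{m\cdot\omega}\hat{\mathcal Z}[m'+\omega]\ge c^{m\cdot\omega}\frac{\hat{\mathcal Z}[m']\hat{\mathcal Z}[\omega]}{\hat{\mathcal Z}[0]}\ge c^{m\cdot\omega}\frac{\hat{\mathcal Z}[m]\hat{\mathcal Z}[\omega]}{\hat{\mathcal Z}[0]} .$$
Multiply the two estimates. ∎

**Lemma 7.** If $N=2$ and $f\ge0$ is summable, then
$$2\,S_n(x,v;v,f)\,G_nf(v)\ge S_n(f,v;v,f)\,G_n(v,x).$$

*Proof.* Work in finite volume. Let $\psi=(\phi^1+i\phi^2)/\sqrt2$, let $\psi'$ be an independent copy, and put $p=\psi+\psi'$ and $q=i(\psi-\psi')$. The interaction of the two copies is a polynomial in $p,\bar p,q,\bar q$ with nonnegative coefficients.

The transform (1.1) of the weight $g^{(k)}$ is a multiple of the derivative $\mathcal F^{(k)}$. By Rolle's theorem and polynomial approximation, it again has the form (1.1). Call it $\mathcal F$.

The single-site generating function of $p,\bar p,q,\bar q$, in independent variables $s,\bar s,t,\bar t$, is $\mathcal F(a)\mathcal F(a')$, where
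$$a+a'=2(s\bar s+t\bar t),\qquad aa'=(s^2+t^2)(\bar s^2+\bar t^2).$$
Since $(1+\alpha a)(1+\alpha a')=1+\alpha(a+a')+\alpha^2aa'$, all its coefficients are nonnegative. Expanding the interaction, every monomial in $p,\bar p,q,\bar q$ has nonnegative expectation. In particular,
$$0\le\tfrac18\big\langle(p_v^2+q_v^2)\,q_v\,\bar q_x\,\bar p(f)^2\big\rangle=2\langle\psi_v^2\bar\psi_x\bar\psi(f)\rangle\,G_nf(v)-\langle\psi_v^2\bar\psi(f)^2\rangle\,G_n(v,x).$$
Finally, $\langle\psi_v^2\bar\psi_x\bar\psi_y\rangle=2S_n(x,v;v,y)$. ∎

The third lemma compares any distant source $f$ with one fixed source $\rho$ in an annulus.

**Lemma 8.** Given $\delta,\epsilon\in(0,1)$ and $b\ge1$, there are $M\ge2$ and $\theta>0$ with the following property. Let $r\ge1$, $R=Mr$ and $\mathbb A=\{r\le|u|\le R\}$, and suppose that $G\ge\delta\gamma$ on $\mathbb A$. Then there is $\rho\ge0$ supported in $\mathbb A$, with $1-\epsilon\le G\rho(0)\le1$, such that
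$$|G_{n'}(f-\rho)(x)|\le G_n(f-\rho)(x)+\epsilon\qquad(x\in B_R)\tag{4.1}$$
for all environments $n\le n'$ (equal if $N=2$) and all summable $f\ge0$ satisfying:

(i) For $u,v\in\mathbb A$, we have $G(u-v)-G_{n'}(u,v)\le\theta\gamma(u-v)$, and both $G_nf(u)$ and $G_{n'}f(u)$ lie within $\theta$ of $1$.

(ii) The function $\Phi=f+G_nf$ satisfies $\Phi\le b$ on $B_{3R}$ and $R^2\sum_{|u|>R}|u|^{-6}\Phi(u)\le b$.

*Proof.* Put $M=e^{s/\theta}$ and $\eta(u)=\theta\gamma(u)\mathbf 1_{\mathbb A}(u)$. Then $\sum_u\eta(u)G(u)\ge c\delta s$. Fix $s\ge1$ with $e^{-c\delta s}\le\epsilon$. We choose $\theta$ small at the end. Constants $C_s$ depend only on $s$ and $b$. In matrix products $\eta$ acts diagonally.

*The source $\rho$.* List $\mathbb A$ as $u_1,u_2,\dots$ in order of nonincreasing norm. Set
$$\varphi(u_j)=\prod_{i<j}\big(1-\eta(u_i)G(u_i)\big),\qquad\rho=\eta\varphi,\qquad k=f-\rho .$$
Telescoping gives $\sum_{i<j}\rho(u_i)G(u_i)=1-\varphi(u_j)$, and also the bounds on $G\rho(0)$. By (2.5) and (i),
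$$|G_nk-\varphi|+|G_{n'}k-\varphi|\le C_s\theta\quad\text{on }\mathbb A.\tag{4.2}$$
This remains true in a large finite volume $\Lambda$, where we now work.

*Two coupled sheets.* Take two copies of $\Lambda$, with environments $n$ and $n'$. Join the two copies $u,u'$ of each site by a rung of strength $t\eta(u)$, where $0\le t\le1$. Let $tE$ be the coupling matrix of the rungs, and let $\mathbb G_t$ be the two-point function. Cutting paths at the first rung and using (M1) and (M2) gives
$$\mathbb G_t\le\mathbb G_0+\mathbb G_0E\mathbb G_t.\tag{4.3}$$

For $0<\alpha\le1$ let $W(x)=(R/\max(|x|,r))^\alpha$. Then $W\ge1$ on $\mathbb A$ and $W\le M^\alpha$ everywhere. Direct summation gives $A\gamma\eta W\le C_1\theta\alpha^{-1}W$. Taking $\alpha=2C_1\theta$ yields
$$\|(A\gamma\eta)^j1\|_\infty\le e^{2C_1s}2^{-j}.$$

Iterate (4.3). In a chain of $j+1$ factors $\gamma$ from $x$ to $y$, one step has length at least $|x-y|/(j+1)$. Bound that factor by $C(j+1)^2\gamma(x-y)$, and the two remaining parts by the last display.

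It follows that all entries of $\mathbb G_t$ and $\tilde{\mathbb G}_t$ are at most $C_s\gamma$. By (4.3), entries between different sheets are at most $C_s\gamma\eta\gamma$.

*The flow in $t$ is almost Gaussian.* Differentiating gives $\dot{\mathbb G}_t=\mathbb G_tE\mathbb G_t-\mathcal E_t$, where
$$\mathcal E_t(x,y)=\sum_u\eta(u)\big[D(x,u;y,u')+D(x,u';y,u)+N\,D(x,y;u,u')\big]$$
and $D$ is the difference bounded in (2.4), taken in the two-sheet system.

In each of these tree diagrams, the vertex $w$ lies on a different sheet from one of $u,u'$. So the sum over $u$ is at most $C_s(k_w,\gamma k_w)$, where $k_w(u)=\eta(u)\gamma(u-w)$. The Hardy–Littlewood–Sobolev inequality gives
$$(k_w,\gamma k_w)\le C\|k_w\|_{4/3}^2\le C\theta\,\bar\eta(w),\qquad\bar\eta(w):=\theta\min\big(r^{-2},|w|^{-2},R^2|w|^{-4}\big).$$
Note that $\sum_w\gamma(x-w)\bar\eta(w)\le Cs$ for all $x$. Letting $\gamma$ act between both sheets, we have shown that
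$$0\le\mathcal E_t\le C_s\theta\ \gamma\,\bar\eta\,(\mathbb G_t+\tilde{\mathbb G}_t).\tag{4.4}$$

*Conclusion.* Write functions on the two sheets as pairs. Put
$$\mathbf y=(G_nk,-G_{n'}k),\qquad\mathbf k_t=(k,-k)-tE\mathbf y,\qquad\mathbf d_t=\mathbb G_t\mathbf k_t-\mathbf y.$$
Then $\mathbf d_0=0$ and $\dot{\mathbf d}_t=\mathbb G_tE\mathbf d_t-\mathcal E_t\mathbf k_t$.

On each sheet $|\mathbf k_t|\le f+C_s\eta$. The transpose of (4.3) then gives
$$(\mathbb G_t+\tilde{\mathbb G}_t)|\mathbf k_t|(w)\le C_s\Big(1+\sum_{|v-w|\le1}\Phi(v)\Big).$$
By (4.4) and (ii), $|\mathcal E_t\mathbf k_t|\le C_s\theta$ on $B_R$. Gronwall's inequality in the sup norm on $B_R$ gives $|\mathbf d_1|\le C_s\theta$ there.

By (4.2), $|\mathbf k_1-(f,-f)|\le C_s\theta\eta$. Therefore
$$\mathbb G_1(f,-f)=(G_nk,-G_{n'}k)+O(C_s\theta)\quad\text{on }B_R.$$
By Lemma 3, the first component of the left side dominates the absolute value of the second. Let $\Lambda\uparrow\mathbb Z^4$ and take $\theta$ small. ∎

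## 5. Proof of Theorem 2

**Proposition 9.** Consider a sequence of admissible models indexed by $j$, scales $L_j\to\infty$, and positive summable functions $F_j$. Suppose that for fixed $\delta>0$ and $b$:

- for each $x$, we have $G(x)\ge\delta\gamma(x)$ for all large $j$;
- $GF_j(0)=1$, $\sup GF_j\le b$ and $\sup F_j\to0$;
- $F_j(x)\le e^{|x-y|/L_j}F_j(y)$ for all $x,y$.

Let $P_j$ give a path $\omega$ from $0$ to $y$ the probability $z(\omega)F_j(y)$. Then $P_j\otimes P_j(\omega\cdot\omega'=1)\to0$.

*Proof.* Suppose instead that these probabilities are at least $p>0$ along a subsequence. In this proof constants may depend on $\delta$, $b$ and $p$.

Pass to a further subsequence along which $N$ is fixed and all the numbers $z_n(\omega)$, $G_n(x,y)$ and $G_nF_j(x)$ converge. Keep the same notation for the first two limits, and call the third $h_n(x)$.

For a finite path $\pi$ from $0$, let $x_\pi$ be its last vertex, and let $\pi^-$ be $\pi$ with that last visit removed. The laws $P_j$ converge to a law $P$ on infinite paths, with
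$$P(\omega\text{ begins with }\pi)=z(\pi^-)\,h_{\pi^-}(x_\pi).$$
By (2.2), the visit numbers have uniformly bounded moments. Also, the expected number of visits to a fixed site after leaving $B_R$ is $O(1/R)$. So moments of visit numbers converge jointly with initial segments. The event $\{\omega\cdot\omega'=1\}$ is closed, so
$$P\otimes P(\omega\cdot\omega'=1)\ge p.\tag{5.1}$$

Fix an initial segment $\pi$ of positive probability. Write $m=\pi^-$, $x=x_\pi$ and $h=h_m(x)>0$. Below we first take $|v|$ large depending on $\pi$, and then $j$ large depending on $v$.

**Step 1.** We claim that
$$G_m(x,v)/G(v)\to h\qquad(|v|\to\infty).\tag{5.2}$$

Fix $\epsilon>0$. Let $\zeta$ range over the finitely many paths from $0$ with as many steps as $\pi$. Apply Lemma 8 with $n=n'=\zeta^-$, and with $f$ equal to either $F_j$ or $\mathbf 1_v/G(v)$.

By (2.3) and Lemma 4(a), the hypotheses hold when $r$ is large, then $|v|$ is large, and then $j$ is large. So $G_{\zeta^-}(f-\rho)(x_\zeta)\ge-\epsilon$ for every $\zeta$. On the other hand, (2.1) gives
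$$\sum_\zeta z(\zeta^-)\,G_{\zeta^-}(f-\rho)(x_\zeta)=G(f-\rho)(0)+o(1)\le2\epsilon .$$
Hence $|G_m(f-\rho)(x)|\le C_\pi\epsilon$ for both choices of $f$. The source $\rho$ is the same for both, so subtracting proves (5.2).

**Step 2.** We claim that there is $c_1>0$, *independent of $\pi$*, such that for large $v$ and $j$,
$$S_m(x,v;v,F_j)\ge c_1h\,\gamma(v).\tag{5.3}$$

Let $\omega,\omega'$ be independent paths from $v$, each with weight $z$ times the value of $F_j$ at its endpoint. By the regularity of $F_j$, the total weight tends to $1$ and the law of each path is asymptotically the translate of $P_j$. So $\omega\cdot\omega'=1$ with probability at least $p-o(1)$. By (2.2), each path avoids $m$ with probability $1-o(1)$.

*Case $N=2$.* Lemma 6 gives $S_m(F_j,v;v,F_j)\ge\kappa p/2$. Now (5.3) follows from Lemma 7 and (5.2).

*Case $N=1$.* Put $f^*=\mathbf 1_x/(hG(v))$. By (5.2), in the limit $j\to\infty$,
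$$G_mf^*(u)=(1+o(1))\,G(u)/G(v)\qquad(|u|\to\infty).\tag{5.4}$$
We use Lemma 8 centred at $v$, with $\epsilon=\kappa p/50$ and $R=\epsilon_1|v|$, where $\epsilon_1\le1/6$.

Condition (ii) holds for $(n,f)=(0,F_j)$ and for $(n,f)=(m,f^*)$, with a constant independent of $\pi$. For the second pair this follows from (5.4) and dominated convergence. The bounded set on which (5.4) gives no control contributes only $O_\pi(|v|^{-2})$. Thus $M$ and $\theta$ do not depend on $\pi$.

By (5.4) and Lemma 4(a), we can fix $\epsilon_1$, independently of $\pi$, so that $|G_mf^*-1|\le\theta/2$ on $v+B_R$.

Split the visit function of $\omega$ as $t+t'$, where $t$ is the part in $v+B_{\epsilon_2r}$. Put
$$Y=\sum_ut'(u)\,\gamma(u-v)\,G_mf^*(u).$$
By (2.2), $E\,\omega(u)\le C\gamma(u-v)$. Hence $E\sum_ut(u)\le C\epsilon_2^2r^2$. By (5.4), $EY\le C\log(|v|/\epsilon_2r)$, which does not depend on $v$ or $\pi$. So with probability at least $p/6$, all of the following hold:

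- $\omega$ avoids $m$;
- given $\omega$, the event $\omega\cdot\omega'=1$ has probability at least $p/2$;
- $\sum_ut(u)\le C\epsilon_2^2r^2$ and $Y\le C\log(|v|/\epsilon_2r)$.

Fix such an $\omega$. Lemma 6 gives $G_tF_j(v)\ge\kappa p/3$.

Choose $\epsilon_2$ small, independently of $\pi$. Then (2.3) gives condition (i) for both triples $(n,n',f)=(0,t,F_j)$ and $(m,m+t,f^*)$. By (2.3), adding $m$ to an environment also changes $G_n\rho(v)$ by only $o(1)$. So (4.1), evaluated at the centre $v$, yields
$$|G_t(F_j-\rho)(v)|\le3\epsilon,\qquad|G_{m+t}(f^*-\rho)(v)|\le3\epsilon .$$
It follows that
$$Q:=G_{m+t}f^*(v)\ge G_tF_j(v)-7\epsilon\ge\kappa p/6 .$$

Consider the paths that contribute to $Q$. By (2.2), their mean number of intersections with $t'$ is at most $CY/Q$. Lemma 6 and Jensen's inequality therefore give
$$G_{m+\omega}f^*(v)\ge Q\,\kappa^{CY/Q}\ge c .$$
Finally $z_m(\omega)\ge z(\omega)$, because $\omega$ avoids $m$. Summing over these $\omega$ proves (5.3).

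**Step 3.** Let $\mathcal N_v$ count the visits to $v$ from the end of $\pi$ onwards.

Joining a path from $x$ to $v$ with a path from $v$ removes one visit to $v$ from their combined visit function. One visit changes a weight by a factor at most $G(0)\le C$, by (2.1). So (5.3) gives, for large $v$,
$$E[\mathcal N_v\mid\pi]\ge c\gamma(v).$$
For large $u$ and $v$, (2.2) and (5.2) give
$$E[\mathcal N_u\mathcal N_v\mid\pi]\le C\big(\gamma(u)+\gamma(v)\big)\gamma(u-v).$$
Neither constant depends on $\pi$.

Condition two independent paths on initial segments $\pi$ and $\pi'$, and put
$$I_r=\sum_{r\le|v|\le r^2}\mathcal N_v\mathcal N'_v .$$
For large $r$ we have $EI_r\ge c\log r$ and $EI_r^2\le C\log^2r$. So $I_r>0$ with probability at least a constant $c_2>0$ that does not depend on $\pi,\pi'$. Letting $r\to\infty$,
$$P\otimes P(\omega\cdot\omega'=\infty\mid\pi,\pi')\ge c_2 .$$
By Lévy's zero–one law, $\omega\cdot\omega'=\infty$ almost surely. This contradicts (5.1). ∎

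*Proof of Theorem 2.* Give a path from $x$ to $y$ the probability $f_L(x)z(\omega)f_L(y)/(f_L,Gf_L)$. Let $\mathcal P_L$ be the probability that two independent such paths meet.

Fix a pairing and its endpoints. By (M1), the corresponding path sum is at most the Wick product. By (M3), it is at least the sum of $\prod_iz(\omega_i)$ over disjoint paths. So the left side in Theorem 2 is at most
$$\binom k2(2k-1)!!\;\mathcal P_L\,(f_L,Gf_L)^k .$$
It remains to show that $\mathcal P_L\to0$ uniformly over admissible models.

If two paths meet, choose a pair of meeting times that is minimal in the product order, and let $w$ be the meeting point. The two initial pieces then satisfy $\omega\cdot\omega'=1$. Let $p_w$ be the probability of this event for two independent paths from $w$, weighted by $f_L$ at their endpoints. Reversing the initial pieces, summing over the continuations and using (2.6), we get
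$$\mathcal P_L\le\frac{\sum_wGf_L(w)^2\,\tilde Gf_L(w)^2\,p_w}{(f_L,Gf_L)^2}\le C\,\frac{(1+\chi_L)^2}{L^4}\cdot\frac1{L^4}\sum_w\frac{p_w}{(1+|w|/L)^8}.$$

Suppose that $\mathcal P_{L_j}$ stays bounded below along a sequence of models with $L_j\to\infty$. Both factors on the right are bounded above, so both stay bounded below. Thus $Z_{L_j}\ge\delta_0>0$ for large $j$, and there are points $w_j=O(L_j)$ with $p_{w_j}$ bounded below.

By Lemma 4, for $x\ne0$ and $4\le H\le L_j/|x|$,
$$c\delta_0H^2|x|^2\le\chi_{H|x|}\le C|x|^2+CH^4|x|^4G(x).$$
Fixing $H$ large gives $G(x)\ge\delta\gamma(x)$ for each $x$ and all large $j$.

By (2.6), the functions $F_j=f_{L_j}(\cdot+w_j)/Gf_{L_j}(w_j)$ satisfy the other hypotheses of Proposition 9. Hence $p_{w_j}\to0$, a contradiction. ∎
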